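\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Emergent reflection positivity and Euclidean invariance\\ of critical and near-critical Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
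\noindent
We consider ferromagnetic Ising models on $\Z^d$, $d\geq 2$, whose couplings decrease with the distance and have a finite second moment. In general these models are neither planar nor reflection positive. We prove that reflection positivity is restored at large scales. Every subsequential scaling limit of the magnetization field, critical or near-critical and with or without a magnetic field, is reflection positive and invariant under all isometries of $\R^d$. It therefore defines a relativistic quantum field theory with a K\"all\'en--Lehmann mass spectrum. No small parameter and no hypothesis on critical exponents is needed. The proof applies a folding inequality twice, in opposite directions, and the two resulting bounds differ by a martingale increment.
\end{abstract}

\section{Introduction}
The critical Ising model on $a\Z^2$ in the field $ha^{15/8}$ has a continuum limit \cite{CGN16} whose mass is of order $h^{8/15}$. This was proved by Camia, Jiang and Newman \cite{CJN20} and, with random currents, by Klausen and Raoufi \cite{KR21}. The word \emph{mass} is justified because the limit is reflection positive and Euclidean invariant. These two properties turn it into a relativistic quantum field theory \cite{OS}, and they give a meaning to predictions about its particles, such as those of Zamolodchikov \cite{Zam89}.

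By universality, both properties should hold for any short-range interaction with the symmetries of the lattice. However, reflection positivity is normally inherited from the lattice, where it is fragile. For a plane bisecting edges, the criterion of \cite{FILS78} asks that the matrix of couplings $(J((i+j-1)e_1))_{i,j\geq1}$ be positive semidefinite. This fails for every finite-range interaction with $J(2e_1)>0$. In this paper we show that the scaling limits are reflection positive nevertheless.

Call the vectors $\pm e_i$ and $\pm e_i\pm e_j$ ($i\neq j$) \emph{roots}. A function $u$ on $\Z^d$ or $\Z^d\setminus\{0\}$ is \emph{monotone} if $u(x)\geq u(y)$ whenever $y-x$ is a multiple of a root and $\abs{x}\leq\abs{y}$. Such a function is invariant under permutations and sign changes of the coordinates. An interaction $J:\Z^d\setminus\{0\}\to[0,\infty)$ is \emph{admissible} if it is monotone and
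\begin{align*}
0<\sum_x \abs{x}^2J(x)<\infty .
\end{align*}
Every non-increasing function of an $\ell^p$-norm, $1\leq p\leq\infty$, is monotone. Thus spread-out models of any range, Kac potentials, exponentially decaying couplings and the power laws $\norm{x}_p^{-d-\alpha}$ with $\alpha>2$ are all covered.

Fix $d\geq2$, an admissible $J$ and a compact set $\mathcal K\subset(0,\infty)\times[0,\infty)$. For $(\beta,h)\in\mathcal K$ let $\av{\cdot}$ be the plus state. For $a\in(0,1]$ define the magnetization field by
\begin{align*}
\Phi^a(f)=\frac1Z\sum_{x\in\Z^d}f(ax)\sigma_x,\qquad Z^2=\Big\langle\Big(\sum_{x:\,ax\in[0,1)^d}\sigma_x\Big)^2\Big\rangle .
\end{align*}
A random tempered distribution $\Phi$ is a \emph{scaling limit} if there are $a_n\to0$ and $(\beta_n,h_n)\in\mathcal K$ along which $\Phi^{a_n}(f)\to\Phi(f)$ in law for every real Schwartz function $f$. Every such sequence of parameters has a convergent subsequence (Lemma \ref{limits}). The parameters may depend on $n$ in any way, so critical and near-critical limits are treated together. Up to a constant factor, the field of \cite{CGN16,CJN20,KR21} is an example.

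We say that $\Phi$ is \emph{reflection positive} in a hyperplane with reflection $\theta$ if its law is $\theta$-invariant and $\E[\overline{\theta F}\,F]\geq0$ for every bounded $F$ that depends only on the restriction of $\Phi$ to one of the two open half-spaces.

\begin{theorem}\label{main}
Let $d\geq2$ and let $J$ be admissible. Every scaling limit is reflection positive in every hyperplane, and its law is invariant under all isometries of $\R^d$.
\end{theorem}

The main step is an estimate on the lattice. We treat coordinate and diagonal planes together by letting
\begin{align*}
\ell(x)=x_1,\quad v=2e_1\qquad\text{or}\qquad \ell(x)=x_1-x_2,\quad v=e_1-e_2 .
\end{align*}
For $k\in\Z$, the reflection in $\{\ell=k\}$ is $\theta_kx=x-(\ell(x)-k)v$. Let $\mathcal F_k$ be generated by the spins in $\{\ell\leq k\}$, and let $\Lip_x(F)$ be half the largest change of $F$ caused by flipping $\sigma_x$.

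\begin{theorem}\label{lattice}
For every $A\geq1$ there is $C=C(d,J,\mathcal K,A)$ such that the following holds for all $a\in(0,1]$, $(\beta,h)\in\mathcal K$ and integers $r,N\geq1$. Let $F$ be a real function of the spins in $\{x:\abs{x}\leq A/a,\ \ell(x)>Nr\}$ with $\Lip_x(F)\leq A/Z$ for all $x$. Then for some $0\leq k<Nr$,
\begin{align*}
\Big|\av{F\,\theta_kF}-\big\langle\av{F\mid\mathcal F_k}^2\big\rangle\Big|\leq C\Big(\frac1{\sqrt N}+\sum_{w:\,\ell(w)>r}\abs{w}^2J(w)\Big).
\end{align*}
\end{theorem}

\noindent Rotation invariance is then obtained in the continuum.

\begin{proposition}\label{rotation}
If a scaling limit is reflection positive in $\{x_1=0\}$ and in $\{x_1=x_2\}$, then its law is invariant under all isometries.
\end{proposition}

\noindent These two statements imply Theorem \ref{main} as follows.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_1,\dots,f_p\in C_c^\infty(\{\ell>0\})$, let $\varphi:\R^p\to\R$ be bounded and Lipschitz, and put $F_n=\varphi(\Phi^{a_n}(f_1),\dots,\Phi^{a_n}(f_p))$. Let $F$ be the same function of $\Phi$. For fixed $r,N$ and large $n$, Theorem \ref{lattice} applies to $F_n$, with $A$ independent of $r,N,n$. The maps $\theta_k$ and $\theta_0$ differ by the translation $kv$, so $\max_{0\leq k<Nr}\norm{\theta_kF_n-\theta_0F_n}_2\to0$ by (\ref{moments}) below. Hence
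\begin{align*}
\E[F\,\theta_0F]=\lim_n\av{F_n\,\theta_0F_n}\geq-C\Big(\frac1{\sqrt N}+\sum_{\ell(w)>r}\abs{w}^2J(w)\Big).
\end{align*}
Letting $r,N\to\infty$ gives $\E[F\,\theta_0F]\geq0$. This extends to all bounded real $F$ in the half-space by density in $L^2$, and to complex $F$ because the form is symmetric. Proposition \ref{rotation} now gives Euclidean invariance, which carries reflection positivity to every hyperplane.
\end{proof}

The bound (\ref{moments}) implies the growth condition (E0$''$) of Osterwalder and Schrader. Their reconstruction theorem \cite{OS} and the Lehmann spectral formula \cite[Chapter 6]{GJ87} give the first part of the next corollary. The second part follows from Theorem \ref{main} by compactness.

\begin{corollary}
\begin{enumerate}
\item[(i)] The moments of every scaling limit are the Schwinger functions of a Wightman field, whose vacuum need not be unique. Away from the origin, the two-point function equals
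\begin{align*}
c+\int_{[0,\infty)}(-\Delta+m^2)^{-1}(0,x)\,\rho(dm)
\end{align*}
for a constant $c\geq0$ and a positive measure $\rho$.
\item[(ii)] For every Schwartz function $f$, every $R\in O(d)$ and every integer $p\geq1$, the difference $\av{\Phi^a(f\circ R)^p}-\av{\Phi^a(f)^p}$ tends to $0$ as $a\to0$, uniformly in $(\beta,h)\in\mathcal K$.
\end{enumerate}
\end{corollary}

\noindent Proposition \ref{nondeg} shows that every admissible $J$ has scaling limits with $\rho\neq0$.

Earlier proofs of emergent symmetry use integrability, a small parameter, or reflection positivity on the lattice. The planar results \cite{CHI15,DKKMO20} are of the first kind. Of the second kind are the results on weak perturbations of the planar model \cite{GGM12,OAI26} and on sufficiently spread-out models above four dimensions \cite{Sak07}. The closest works are of the third kind. Qiu \cite{Qiu26} obtained rotation invariance of limiting two-point functions of reflection positive cubic lattice models by combining two families of mirrors and continuing analytically in the angle. See also \cite{Rot26} for three-dimensional spin models and \cite{Phi26} for $\Phi^4_2$. The proof of Proposition \ref{rotation} follows the same strategy, for which we claim no novelty. We give it in full because we need all moments, and can use neither positivity on the lattice nor scale invariance. The new ingredient is Theorem \ref{lattice}. It is similar in spirit to the emergent planarity of Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW19}, where another exact property of the nearest-neighbour model reappears at large distances.

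We do not prove that the limits are unique or independent of $J$, nor that the mass exponent in the plane is $8/15$ for general $J$. Monotonicity of $J$ is essential to our argument. Without it, a folding inequality is known with a multiplicative constant \cite[Appendix A]{ADTW19}, but we need that constant to be one.

\section{Preliminaries}
We set $J(0)=0$ and note that $J(e_1)=\max J>0$. For finite $\Lambda\subset\Z^d$, the measure $\av{\cdot}_\Lambda$ gives a configuration $\sigma\in\{\pm1\}^{\Z^d}$ with $\sigma\equiv1$ outside $\Lambda$ a weight proportional to
\begin{align*}
\exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\neq\emptyset}J(x-y)\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big).
\end{align*}
These measures decrease stochastically to $\av{\cdot}$ as $\Lambda\uparrow\Z^d$, see \cite{FV17}. We write $G(x)=\av{\sigma_0\sigma_x}\geq0$ and $L=1/a$. A function is \emph{local} if it depends on finitely many spins. Constants $c,C>0$ may change from line to line and are uniform in $a$ and $(\beta,h)\in\mathcal K$.

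\subsubsection*{Correlation inequalities}
In a finite ferromagnet with arbitrary real fields, increasing functions $F,F'$ satisfy
\begin{align}\tag{FKG}
\Cov(F,F')\geq0 .
\end{align}
By taking limits, this holds for continuous increasing functions under $\av{\cdot}$, also after conditioning on the spins in any set. Since $\sum_x\Lip_x(F)\sigma_x\pm F$ is increasing for every local $F$, it follows as in \cite{New80} that
\begin{align}\tag{COV}
\abs{\Cov(F,F')}\leq\sum_{x,y}\Lip_x(F)\Lip_y(F')\Cov(\sigma_x,\sigma_y).
\end{align}
Ding, Song and Sun \cite[Corollary 1.3]{DSS23} proved that in a finite ferromagnet, $\Cov(\sigma_x,\sigma_y)$ is largest when all fields vanish. Together with Griffiths' inequality this gives
\begin{align}\tag{DSS}
\Cov(\sigma_x,\sigma_y)\leq G(x-y)
\end{align}
for the model with couplings $\beta J$ on any finite set, in arbitrary real fields. Finally, Newman's Gaussian inequality \cite{New75}, applied with a ghost spin, gives
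\begin{align}\tag{GAUSS}
\av{\sigma_{x_1}\cdots\sigma_{x_n}}\leq\sum_{j=2}^nG(x_1-x_j)\Big\langle\prod_{i\neq1,j}\sigma_{x_i}\Big\rangle+\av{\sigma_{x_1}}\av{\sigma_{x_2}\cdots\sigma_{x_n}} .
\end{align}

\subsubsection*{Folding}
The next lemma is a form of the inequalities of Messager and Miracle-Sol\'e, Schrader and Hegerfeldt \cite{MMS77,Sch77,Heg77}. It is the step that requires $J$ to be monotone rather than just symmetric. Let $\theta$ be a reflection that preserves $\Z^d$ and whose mirror is orthogonal to a root. Call the two open half-spaces \emph{left} and \emph{right}.

\begin{lemma}\label{fold}
Let $F$ be an increasing local function of the right spins. Let $U$ be a local function that is increasing in each right spin and decreasing in each left spin, with arbitrary dependence on the spins in the mirror. Then
\begin{align*}
\av{F\,(U-\theta U)}\geq0 .
\end{align*}
\end{lemma}
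\begin{proof}
It suffices to consider $\av{\cdot}_\Lambda$ with $\Lambda$ large and $\theta\Lambda=\Lambda$. For $x$ on the right, write $\sigma_x=t_x+q_x$ and $\sigma_{\theta x}=t_x-q_x$. For distinct $x,y$ on the right, the four bonds between $\{x,\theta x\}$ and $\{y,\theta y\}$ contribute
\begin{align*}
2\beta\big(J(x-y)+J(x-\theta y)\big)t_xt_y+2\beta\big(J(x-y)-J(x-\theta y)\big)q_xq_y
\end{align*}
to the exponent. We have $J(x-y)\geq J(x-\theta y)$, because $y-\theta y$ is a multiple of a root and $\abs{x-y}\leq\abs{x-\theta y}$. All other terms, including $\sigma_x\sigma_{\theta x}=2t_x^2-1$, depend only on $t$ and the spins in the mirror.

Condition on $t$ and the spins in the mirror. The variables $q_x=\pm1$ at the sites with $t_x=0$ then form a ferromagnet in zero field. Both $F$ and $U-\theta U=U(t,q)-U(t,-q)$ are increasing in $q$. The latter is odd in $q$, so its conditional mean vanishes, and (FKG) gives the claim.
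\end{proof}

Suppose that $y-x$ is a multiple of a root and $\abs{x}<\abs{y}$. Taking for $\theta$ the reflection that exchanges $x$ and $y$, with $F=\sigma_0$ and $U=\sigma_x$, we get $G(x)\geq G(y)$. So $G$ is monotone. In particular,
\begin{align}\tag{MMS}
G(y)\geq G(\norm{y}_1e_1)\geq G(\norm{x}_\infty e_1)\geq G(x)\qquad\text{if }\norm{y}_1\leq\norm{x}_\infty .
\end{align}

\subsubsection*{Conditioning on a half-space}
For an increasing local $F$, put $g_k^\Lambda=\av{F\mid\mathcal F_k}_\Lambda$. This is an increasing function of the spins in $\Lambda\cap\{\ell\leq k\}$. The following fact is familiar from the global Markov property of the plus state \cite{Fol80}.

\begin{lemma}\label{half}
As $\Lambda\uparrow\Z^d$, the functions $g_k^\Lambda$ decrease pointwise to a version of $\av{F\mid\mathcal F_k}$.
\end{lemma}
\begin{proof}
By monotonicity in the boundary condition they decrease to some $g$. We may assume $F\geq0$. Let $U\geq0$ be increasing, local and $\mathcal F_k$-measurable. For $\Lambda_0\subset\Lambda$,
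\begin{align*}
\av{gU}\leq\av{g_k^\Lambda U}\leq\av{g_k^\Lambda U}_\Lambda=\av{FU}_\Lambda\leq\big\langle g_k^{\Lambda_0}U\big\rangle_\Lambda .
\end{align*}
Letting $\Lambda$ and then $\Lambda_0$ increase to $\Z^d$ gives $\av{gU}=\av{FU}$. Such $U$ span the local $\mathcal F_k$-measurable functions.
\end{proof}

\subsubsection*{Scaling limits}
Let $Q=[0,L)^d\cap\Z^d$. A lattice box $B$ of side at most $AL$ is covered by $C_A$ translates of $Q$, so $\langle(\sum_{x\in B}\sigma_x)^2\rangle\leq C_AZ^2$. By Cauchy--Schwarz, $\abs{Q}\sum_{x\in B}G(x)\leq\sum_{y\in Q}\sum_{x\in B+Q}G(x-y)\leq C_AZ^2$. Thus, wherever $B$ is placed,
\begin{align}\label{box}
\sum_{x\in B}G(x)\leq C_AZ^2L^{-d}.
\end{align}
The same covering and Newman's inequality give, with $\norm{f}_*=\sum_{k\in\Z^d}\sup_{k+[0,1)^d}\abs{f}$,
\begin{align}\label{moments}
\av{\Phi^a(f)^{2p}}\leq(2p-1)!!\,\av{\Phi^a(\abs{f})^2}^p\leq(2p-1)!!\,(C\norm{f}_*)^{2p}.
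\end{align}
For a scaling limit, write $S_n(f_1\otimes\dots\otimes f_n)=\E[\Phi(f_1)\cdots\Phi(f_n)]$ and $S_0=1$.

\begin{lemma}\label{limits}
Every sequence of parameters with $a_n\to0$ has a subsequence along which a scaling limit exists. The moments converge and determine the law of the limit. This law is invariant under translations and under permutations and sign changes of the coordinates. Moreover:
\begin{enumerate}
\item[(i)] $S_n$ is a positive Radon measure. On the set of $n$-tuples of distinct points it has a locally bounded density $s_n$.
\item[(ii)] There is $\alpha\geq0$ such that the restriction of $S_n$ to $\{x_1=x_2\}$ is $\alpha\,\delta(x_1-x_2)\otimes S_{n-2}$ for every $n\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{moments}) the characteristic functionals are equicontinuous on Schwartz space, so a diagonal argument and Minlos' theorem give a limit. The statements on moments and symmetries also follow from (\ref{moments}). The $S_n$ are limits of positive, locally uniformly bounded measures.

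By (MMS) and (\ref{box}), $L^{2d}G(x)/Z^2$ is bounded when $ax$ stays in a compact subset of $\R^d\setminus\{0\}$. Hence $S_2$ is the sum of a term $\alpha\delta(x_1-x_2)$ and a measure with a density that is locally bounded off the diagonal. Also, $S_1$ is a multiple of Lebesgue measure. The inequality (GAUSS) passes to the limit as an inequality of measures, and (i) follows by induction. Of the terms on its right side, only $j=2$ can charge $\{x_1=x_2\}$. This proves the upper bound in (ii). The lower bound is Griffiths' inequality $S_n\geq S_2\otimes S_{n-2}$.
\end{proof}

\section{Main result}
Write $\theta=\theta_0$ and let $\{\ell>0\}$ be the right half-space. The idea is easiest to see when $J$ has finite range $r$ in the direction $\ell$. Let $F$ be increasing and supported far to the right. Its conditional expectation given $\mathcal F_0$ is an increasing function of spins in or to the left of the mirror. Its conditional expectation given $\mathcal F_r$ is an increasing function of spins to the right of the mirror. Lemma \ref{fold} applies to the two functions with opposite signs. But they are nearby terms of a martingale with many steps, so typically they are almost equal. Both inequalities must then be almost equalities.

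\begin{proposition}\label{sandwich}
Let $r\geq1$ and let $F,F'$ be increasing local functions of the spins in $\{\ell>r\}$. Put $g_k=\av{F'\mid\mathcal F_k}$, $g_k^\Lambda=\av{F'\mid\mathcal F_k}_\Lambda$ and
\begin{align*}
T_r(F,F')=\sum_{y:\,\ell(y)>0}c_y\av{F\,(\sigma_y-\sigma_{\theta y})},\qquad c_y=\sup_\Lambda\Lip_{\theta y}(g_r^\Lambda).
\end{align*}
Then
\begin{align*}
0\leq\av{F\,\theta F'}-\big\langle\av{F\mid\mathcal F_0}\av{F'\mid\mathcal F_0}\big\rangle\leq2\sqrt{\Var F}\,\norm{g_r-g_0}_2+T_r(F,F').
\end{align*}
\end{proposition}
\begin{proof}
The state is $\theta$-invariant and $\theta F$ is $\mathcal F_0$-measurable. Therefore
\begin{align*}
\av{F\,\theta F'}=\av{\theta F\,F'}=\av{\theta F\,g_0}=\av{F\,\theta g_0}.
\end{align*}
Also $\langle\av{F\mid\mathcal F_0}g_0\rangle=\av{Fg_0}$, so the quantity to be bounded is $\av{F(\theta g_0-g_0)}$. It is nonnegative by Lemma \ref{fold} with $U=\theta g_0^\Lambda$ and Lemma \ref{half}.

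For the upper bound take
\begin{align*}
U=g_r^\Lambda-\sum_{y:\,\ell(y)>0,\ \theta y\in\Lambda}c_y\sigma_{\theta y}.
\end{align*}
This function is increasing in the right spins. By the choice of $c_y$ it is decreasing in the left spins. Lemma \ref{fold} gives
\begin{align*}
\av{F(\theta g_r^\Lambda-g_r^\Lambda)}\leq\sum_{y:\,\ell(y)>0,\ \theta y\in\Lambda}c_y\av{F(\sigma_y-\sigma_{\theta y})}.
\end{align*}
By the same lemma, every term of $T_r(F,F')$ is nonnegative. Letting $\Lambda\uparrow\Z^d$ we obtain $\av{F(\theta g_r-g_r)}\leq T_r(F,F')$. Finally, $(\theta g_0-g_0)-(\theta g_r-g_r)$ has mean zero and $L^2$-norm at most $2\norm{g_r-g_0}_2$, so Cauchy--Schwarz completes the proof.
\end{proof}

If $J(w)=0$ whenever $\ell(w)>r$, then $g_r^\Lambda$ does not depend on the left spins and $T_r=0$. For interactions of infinite range we need the following bound, which is proved in Section \ref{sec:tail}.

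\begin{proposition}\label{tail}
Let $F,F'$ be increasing functions of the spins in $\{x:\abs{x}\leq AL,\ \ell(x)>r\}$ such that $\Lip_x(F)$ and $\Lip_x(F')$ are at most $A/Z$ for all $x$. Then, with $C=C(d,J,\mathcal K,A)$,
\begin{align*}
T_r(F,F')\leq C\sum_{w:\,\ell(w)>r}\abs{w}^2J(w).
\end{align*}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $B=\{x:\abs{x}\leq AL,\ \ell(x)>Nr\}$. We may assume $B\neq\emptyset$, so that $Nr\leq2AL$. Write $F=F_1-F_2$ with $F_2=\frac AZ\sum_{x\in B}\sigma_x$. Both $F_1$ and $F_2$ are increasing, with $\Lip_x(F_i)\leq2A/Z$. By (COV) and (\ref{box}) their variances are at most $C$. Martingale increments are orthogonal, so
\begin{align*}
\sum_{j=0}^{N-1}\sum_{i=1}^2\norm{\av{F_i\mid\mathcal F_{(j+1)r}}-\av{F_i\mid\mathcal F_{jr}}}_2^2\leq C .
\end{align*}
Choose $j$ for which the inner sum is at most $C/N$, and put $k=jr$. The translation by $-ke_1$ moves the mirror $\{\ell=k\}$ to $\{\ell=0\}$. After this translation, Propositions \ref{sandwich} and \ref{tail} apply with $3A$ in place of $A$. They give, for $i,i'\in\{1,2\}$,
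\begin{align*}
\Big|\av{F_i\,\theta_kF_{i'}}-\big\langle\av{F_i\mid\mathcal F_k}\av{F_{i'}\mid\mathcal F_k}\big\rangle\Big|\leq C\Big(\frac1{\sqrt N}+\sum_{\ell(w)>r}\abs{w}^2J(w)\Big).
\end{align*}
The theorem follows by bilinearity.
\end{proof}

White noise and constant fields satisfy Theorem \ref{main} trivially. We check that other limits always occur.

\begin{proposition}\label{nondeg}
For every $d\geq2$ and every admissible $J$, there is a scaling limit with $h_n=0$ and $\beta_n\uparrow\beta_c$ whose density $s_2$ is not constant.
\end{proposition}
\begin{proof}
Take $h=0$, write $Z=Z(L)$, and put $r_k(\beta)=Z(2^{k+1})^2/Z(2^k)^2$ and $\tau=2^{d+1/2}$. We use two facts from \cite{DCT16}. First, $G$ is summable for $\beta<\beta_c$, so $r_k(\beta)\to2^d$ as $k\to\infty$. Second, the limit $G^-$ of $G$ as $\beta\uparrow\beta_c$ satisfies $\beta_c\sum_{x\in S,\,y\notin S}G^-(x)J(y-x)\geq1$ for every finite $S\ni0$.

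Summing the last inequality over $S=[-k,k]^d$ with $k\leq L/2$ gives $\sum_{\norm{x}_\infty\leq L/2}G^-(x)\geq cL$. Thus $\lim_{\beta\uparrow\beta_c}Z(L)^2\geq cL^{d+1}$, and $\lim_{\beta\uparrow\beta_c}r_k(\beta)>\tau$ for infinitely many $k$. We can therefore find $\beta_n\uparrow\beta_c$ and $k_n\to\infty$ with $r_{k_n}(\beta_n)\geq\tau\geq r_{k_n+1}(\beta_n)$. Take a subsequential limit with $a_n=2^{-k_n}$.

If $s_2$ were constant, the $S_2$-measure of $[0,s)^d\times[0,s)^d$ would be $\zeta(s)=\alpha s^d+(1-\alpha)s^{2d}$ with $\alpha\in[0,1]$. We would then have $\zeta(2)\geq\tau\geq\zeta(4)/\zeta(2)$. For $0<\alpha<1$ this contradicts $\zeta(4)>\zeta(2)^2$. For $\alpha\in\{0,1\}$ it contradicts $\tau\notin\{2^d,4^d\}$.
\end{proof}

\section{Proof of Proposition \ref{tail}}\label{sec:tail}
For $k\geq0$ define
\begin{align*}
D(k)=\sum_{z:\,\ell(z)=k}\big(G(z)-G(z+v)\big).
\end{align*}
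Every term is nonnegative because $G$ is monotone. The next lemma takes the place of the infrared bound, whose usual proof needs reflection positivity.

\begin{lemma}\label{layers}
For every $n\geq1$ we have $\sum_{k=0}^{n}D(k)\leq Cn$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be generated by the spins in $\{\ell=0\}$ and let $Y$ be a finite set of sites in this layer. Put
\begin{align*}
M_k=\sum_{y\in Y}\sigma_{y+kv},\qquad M_k'=\sum_{y\in Y}\sigma_{y+e_1+kv},\qquad V(k)=\av{(M_k-M_0)^2}.
\end{align*}
Then $\theta M_k=M_{-k}$ and $\theta M_0'=M_{-1}'$. Since $\theta$ fixes the layer pointwise, a function and its reflection have the same conditional expectation given $\mathcal G$.

We first bound $V(1)$. Let $\psi_y=\tanh(h+\beta\sum_xJ(x-y)\sigma_x)$ be the conditional expectation of $\sigma_y$ given all other spins, and put $\Psi=\sum_{y\in Y}\psi_y$. The variable $\sigma_y-\psi_y$ is orthogonal to every function that does not depend on $\sigma_y$. For $y'\neq y$, the variable $\sigma_{y'}-\psi_{y'}$ is within $\beta J(y-y')$ of such a function. Hence $\av{(\Psi-M_0)^2}\leq C\abs{Y}$.

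Let $b=\beta J(e_1)/\cosh^2(h+\beta\sum_xJ(x))$. Then $\Psi-bM_0'$ is increasing, so (FKG) gives $\Var(\Psi\mid\mathcal G)\geq b^2\Var(M_0'\mid\mathcal G)$. Therefore
\begin{align*}
V(1)=\av{(M_0'-\theta M_0')^2}\leq4\av{\Var(M_0'\mid\mathcal G)}\leq4b^{-2}\av{(\Psi-M_0)^2}\leq C\abs{Y}.
\end{align*}

Next, given $\mathcal G$, the variables $M_k-M_0$ and $M_{-k}-M_0$ are increasing and have the same mean. By (FKG) their product has nonnegative expectation, so
\begin{align*}
V(2k)=2V(k)-2\av{(M_k-M_0)(M_{-k}-M_0)}\leq2V(k).
\end{align*}
Thus $V(n)\leq Cn\abs{Y}$ when $n$ is a power of $2$. Expanding the square gives
\begin{align}\label{even}
\sum_{y,y'\in Y}\big(G(z)-G(z+nv)\big)\leq Cn\abs{Y}
\end{align}
with $z=y'-y$. The same bound holds with $z=y'-y+e_1$. Indeed, in that case $G(z-nv)=G(z+(n-1)v)\leq G(z)$, so the left side of (\ref{even}) is at most
\begin{align*}
\sum_{y,y'\in Y}\big(2G(z)-G(z+nv)-G(z-nv)\big)=\av{(M_0-M_n)(M_0'-M_n')}\leq V(n).
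\end{align*}
Divide by $\abs{Y}$ and let $Y$ run through growing boxes of the layer. By Fatou's lemma,
\begin{align*}
\sum_{k<2n}D(k)=\sum_{z:\,\ell(z)\in\{0,1\}}\big(G(z)-G(z+nv)\big)\leq Cn .
\end{align*}
Since $D\geq0$, the bound for general $n$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
Let $B=\{x:\abs{x}\leq AL,\ \ell(x)>r\}$ and fix $y$ with $\ell(y)=j\geq1$. The function $g_r^\Lambda$ is the expectation of $F'$ in a ferromagnet on $\Lambda\cap\{\ell>r\}$. In that model, $\sigma_{\theta y}$ contributes the field $\beta J(u-\theta y)\sigma_{\theta y}$ at the site $u$. Let $\sigma_{\theta y}$ vary continuously in $[-1,1]$ and differentiate. Then (COV), (DSS) and (\ref{box}) give
\begin{align}\label{cy}
c_y\leq\beta\sum_{u:\,\ell(u)>r}J(u-\theta y)\,\frac AZ\sum_{x\in B}G(x-u)\leq\frac{CZ}{L^d}\sum_{w:\,\ell(w)>r+j}J(w).
\end{align}
Lemma \ref{fold}, applied to the increasing function $\frac AZ\sum_{x\in B}\sigma_x-F$ and $U=\sigma_y$, gives
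\begin{align}\label{Fy}
\av{F(\sigma_y-\sigma_{\theta y})}\leq\frac AZ\sum_{x\in B}\big(G(x-y)-G(x-\theta y)\big).
\end{align}

Fix $x\in B$ with $\ell(x)=i$. Let $z$ be the element of $\{x-y,\theta(x-y)\}$ with $\ell(z)=\abs{i-j}$. Then $G(x-y)=G(z)$ and $x-\theta y=z+\min(i,j)v$. As $y$ runs through its layer, so does $z$. Hence
\begin{align*}
\sum_{y:\,\ell(y)=j}\big(G(x-y)-G(x-\theta y)\big)=\sum_{s=0}^{\min(i,j)-1}D(\abs{i-j}+2s).
\end{align*}
Sum the right side over $1\leq i\leq2AL$. A term $D(k)$ occurs only if $\abs{i-k}\leq j$. So it occurs at most $C\min(j,L)$ times, and only for $k\leq2AL+j$. By Lemma \ref{layers} the total is at most $C\min(j,L)(L+j)\leq CjL$.

Each layer contains at most $CL^{d-1}$ points of $B$, so the sum of (\ref{Fy}) over $\{\ell(y)=j\}$ is at most $CjL^d/Z$. Together with (\ref{cy}) this yields
\begin{align*}
T_r(F,F')\leq C\sum_{j\geq1}j\sum_{w:\,\ell(w)>r+j}J(w)\leq C\sum_{w:\,\ell(w)>r}\abs{w}^2J(w).
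\end{align*}
\end{proof}

\section{Proof of Proposition \ref{rotation}}
By the symmetries in Lemma \ref{limits}, it suffices to treat the rotations $R_\varphi$ of the first two coordinates. We write $\R^d=\R^2\times\R^{d-2}$ and let $\tau_z$ denote translation by $z\in\R^2$. For open $O\subset\R^2$, let $\mathcal A(O)$ be the bounded complex random variables that are measurable with respect to the $\Phi(f)$ with $f\in C_c^\infty(O\times\R^{d-2})$.

We recall the construction of \cite{OS,GJ87}. Let $e\in\R^2$ be a unit vector along an axis or a diagonal, let $e^\perp=R_{\pi/2}e$, and let $\theta$ be the reflection in $\{z\cdot e=0\}$. By assumption and symmetry, the form $([F'],[F])=\E[\overline{\theta F'}F]$ is positive semidefinite on $\mathcal A(\{z\cdot e>0\})$. It defines a Hilbert space $\mathcal H_e$, in which $\norm{[F]}\leq\norm{F}_2$.

For $W\in\mathcal A(\{\abs{z\cdot e}<\varepsilon\})$, set $B_W[F]=[\tau_{\varepsilon e}W\cdot\tau_{2\varepsilon e}F]$. Its formal adjoint is $B_{\overline{\theta W}}$, so $\norm{(B_W^*B_W)^n[F]}\leq\norm{W}_\infty^{2n}\norm{F}_\infty$. Iterating the Cauchy--Schwarz inequality shows that $B_W$ is well defined with $\norm{B_W}\leq\norm{W}_\infty$. In particular, $T(z)[F]=[\tau_zF]$ is a contraction for $z\cdot e\geq0$. These operators are strongly continuous in $z$, self-adjoint along $e$ and unitary along $e^\perp$. Thus
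\begin{align*}
T(z)=\exp\big(-(z\cdot e)H+i(z\cdot e^\perp)P\big)
\end{align*}
for commuting self-adjoint operators $H\geq0$ and $P$. If $z_1\cdot e\geq\varepsilon$ and $(z_{j+1}-z_j)\cdot e\geq2\varepsilon$ for all $j$, then
\begin{align}\label{product}
\Big[\prod_{j=1}^n\tau_{z_j}W_j\Big]=T(z_1-\varepsilon e)\,B_{W_1}\,T(z_2-z_1-2\varepsilon e)\,B_{W_2}\cdots B_{W_n}[1].
\end{align}
The scalar product with $[1]$ is the expectation of the product. For this expectation, the first factor $T$ and the condition on $z_1$ can be dropped.

The diagonal mirror enters only through the following light cone condition.

\begin{lemma}\label{cone}
For $e\in\{e_1,e_2\}$ we have $\abs{P}\leq H$.
\end{lemma}
\begin{proof}
Take $e=e_1$ and $F\in\mathcal A(O)$, where $O$ is a bounded open subset of $\{z\cdot e>0\}$. Such vectors are dense. Let $\nu(dE,dp)$ be the joint spectral measure of $(H,P)$ in $[F]$. Choose $t_0$ so large that a line orthogonal to $(1,1)$ separates $\theta O$ from $O+t_0e_1$. For $s,t\geq0$ put
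\begin{align*}
\kappa(s,t)=\E\big[\overline{\theta F}\;\tau_{(t_0+s+t,\,s-t)}F\big]=\int e^{-t_0E}e^{-s(E-ip)-t(E+ip)}\,d\nu .
\end{align*}
The variable $t$ translates $F$ along the separating line, and $s$ moves it away from the line. Using the semigroup of the diagonal direction, $s\mapsto\kappa(s,t)$ therefore extends holomorphically to $\operatorname{Re}s>0$, with $\abs{\kappa}\leq\norm{F}_\infty^2$.

Fix $\lambda>0$ and write $\zeta=\lambda+E-ip$. For real $y$,
\begin{align*}
\int_0^\infty\!\!\int_0^\infty s^{iy}t^{-iy}e^{-\lambda(s+t)}\kappa(s,t)\,ds\,dt=\abs{\Gamma(1+iy)}^2\int e^{-t_0E}\abs{\zeta}^{-2}e^{2y\arg\zeta}\,d\nu .
\end{align*}
Rotate the $s$-contour to $\arg s=\gamma\operatorname{sign}y$, where $0<\gamma<\pi/2$. This bounds the left side by $Ce^{-\gamma\abs{y}}$, with $C$ independent of $y$. Since $\abs{\Gamma(1+iy)}^2=\pi y/\sinh(\pi y)\geq e^{-\pi\abs{y}}$, letting $y\to\pm\infty$ gives $2\abs{\arg\zeta}\leq\pi-\gamma$ for $\nu$-almost every $(E,p)$. Letting $\gamma\uparrow\pi/2$ and $\lambda\downarrow0$ gives $\abs{p}\leq E$.
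\end{proof}

We can now rotate by a complex angle $\varphi=\varphi_0+i\chi$. Let $z\in\R^2$, $b>0$ and $t=R_{\varphi_0}z\cdot e>0$. In the spectral representation, the real part of the exponent of $T(R_\varphi z-be)$ is
\begin{align}\label{boost}
-(t\cosh\chi-b)E-tp\sinh\chi\leq-(te^{-\abs{\chi}}-b)E .
\end{align}
So $T(R_\varphi z-be)$ is a contraction, holomorphic in $\varphi$, wherever $te^{-\abs{\chi}}>b$.

Call $\mathbf z=(z_1,\dots,z_n)\in(\R^2)^n$ \emph{generic} if $(z_i-z_j)\cdot(z_k-z_l)\neq0$ for all $i\neq j$ and $k\neq l$. Almost every $\mathbf z$ is generic. For generic $\mathbf z$ and any real $\varphi$, the points $R_\varphi z_j$ have distinct first coordinates or distinct second coordinates. By compactness there is $\delta=\delta(\mathbf z)>0$ such that, for each $\varphi$, all gaps exceed $\delta$ in at least one of these two coordinates.

Fix a smooth radial probability density $\omega$ with compact support in the open unit disc, and put $\omega_\varepsilon=\varepsilon^{-2}\omega(\cdot/\varepsilon)$. For real $\eta_1,\dots,\eta_n\in C_c^\infty(\R^{d-2})$ (omitted if $d=2$), define
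\begin{align*}
X_j=\Phi(\omega_\varepsilon\otimes\eta_j),\qquad u(\varphi)=\E\prod_{j=1}^n\tau_{R_\varphi z_j}X_j .
\end{align*}
Define $u_K$ in the same way, with $X_j$ replaced by $W_j=\max(-K,\min(X_j,K))$. From now on, constants may depend on $n$, $\mathbf z$ and $\eta$.

A fixed box contains $c\varepsilon^{-2}$ disjoint translates of the support of $\omega_\varepsilon\otimes\eta_j$. Since $S_2$ is positive and translation invariant, $f=\omega_\varepsilon\otimes\abs{\eta_j}$ satisfies $S_2(f\otimes f)\leq C\varepsilon^{-2}$. By (\ref{moments}), the variables $\varepsilon X_j$ have Gaussian tails uniformly in $\varepsilon$. Hence
\begin{align}\label{trunc}
\sup_{\varphi\in\R}\abs{u(\varphi)-u_K(\varphi)}\leq C\varepsilon^{-n}e^{-c\varepsilon^2K^2}.
\end{align}

Let $\mathbf z$ be generic and $2\varepsilon<\delta$. Near any real angle, order the points along a coordinate whose gaps exceed $\delta$ and use (\ref{product}) and (\ref{boost}). The resulting continuations agree on the real axis. Therefore $u_K$ extends holomorphically to the strip $\abs{\operatorname{Im}\varphi}<\log(\delta/2\varepsilon)$, where it is bounded by $K^n$. Its Fourier coefficients satisfy
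\begin{align}\label{fourier}
\abs{\hat u_K(k)}\leq K^n(2\varepsilon/\delta)^{\abs{k}} .
\end{align}

We apply this to the angular components of the density $s_n$,
\begin{align*}
s_n^{(k)}(x_1,\dots,x_n)=\frac1{2\pi}\int_0^{2\pi}s_n(R_\varphi x_1,\dots,R_\varphi x_n)e^{-ik\varphi}\,d\varphi .
\end{align*}
Let $s_{n,\eta}^{(k)}(\mathbf z)$ be the integral of $s_n^{(k)}$ against $\eta_1\otimes\dots\otimes\eta_n$ in the remaining coordinates. It is locally bounded on tuples of distinct points. Because $\omega$ is radial,
\begin{align}\label{mollify}
\hat u(k)=\big(s_{n,\eta}^{(k)}*\omega_\varepsilon^{\otimes n}\big)(\mathbf z).
\end{align}
As $\varepsilon\to0$, this tends to $s_{n,\eta}^{(k)}(\mathbf z)$ for almost every $\mathbf z$. Let $d_n$ be the supremum of those $\abs{k}$ for which $s_n^{(k)}$ is not almost everywhere zero. We set $d_n=0$ if $n=0$ or $s_n=0$.

\begin{claim}\label{degree}
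We have $d_n\leq n$, and $d_n$ is a multiple of $4$.
\end{claim}
\begin{proof}
Take $K=\varepsilon^{-1}\log(1/\varepsilon)$ in (\ref{trunc}) and (\ref{fourier}). For $\abs{k}>n$ this gives $\hat u(k)\to0$ as $\varepsilon\to0$. Since $\eta$ is arbitrary, (\ref{mollify}) shows that $s_n^{(k)}=0$. The second statement follows from invariance under $R_{\pi/2}$.
\end{proof}

\noindent In particular, $u$ is a trigonometric polynomial of degree at most $d_n$.

\begin{claim}\label{convex}
For all $p,q\geq0$ we have $2d_{p+q}\leq d_{2p}+d_{2q}$.
\end{claim}
\begin{proof}
Let $n=p+q$ and assume $d_n>0$. Take $e=e_1$. Since $s_n$ is real, we can choose $\eta$ with $s_{n,\eta}^{(d_n)}\neq0$ on a set of positive measure. By translation invariance, and after relabelling, a subset of positive measure has $z_j\cdot e<0$ for $j\leq p$ and $z_j\cdot e>0$ for $j>p$.

Let $\mathbf z_-$ consist of the first $p$ points and their reflections, and let $\mathbf z_+$ consist of the last $q$ points and their reflections. These two tuples are generic for almost every $\mathbf z$. Indeed, each scalar product in the definition is a polynomial in $\mathbf z$ that does not vanish when the points are distinct and lie on the first axis. Fix $\mathbf z$ in the above subset such that $\mathbf z,\mathbf z_-,\mathbf z_+$ are generic and (\ref{mollify}) converges to $s_{n,\eta}^{(k)}(\mathbf z)$ for all $k$. Let $u^\pm$ and $u_K^\pm$ be the functions associated with $\mathbf z_\pm$, where $z_j$ and $\theta z_j$ both carry $\eta_j$.

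Fix $\chi\in\R$ and let $\varepsilon$ be small. By (\ref{product}) and (\ref{boost}), the vectors
\begin{align*}
\Psi_-(\varphi)=\Big[\prod_{j\leq p}\tau_{R_\varphi\theta z_j}W_j\Big],\qquad\Psi_+(\varphi)=\Big[\prod_{j>p}\tau_{R_\varphi z_j}W_j\Big]
\end{align*}
continue holomorphically from small real $\varphi$ to a neighbourhood of the segment $[0,i\chi]$. The $W_j$ are real and $\theta$-invariant, and $\theta R_{-\varphi}\theta=R_\varphi$. Therefore
\begin{align*}
u_K(\varphi)=\big(\Psi_-(-\bar\varphi),\Psi_+(\varphi)\big),\qquad u_K^\pm(\varphi)=\big(\Psi_\pm(-\bar\varphi),\Psi_\pm(\varphi)\big),
\end{align*}
first for small real $\varphi$ and then by continuation. At $\varphi=i\chi$ we have $-\bar\varphi=\varphi$, so Cauchy--Schwarz gives
\begin{align}\label{CS}
\abs{u_K(i\chi)}^2\leq u_K^-(i\chi)\,u_K^+(i\chi).
\end{align}

Keep $\varepsilon$ fixed and let $K\to\infty$. The $k$-th Fourier coefficient of $u_K-u$ is at most $C_\varepsilon e^{-c_\varepsilon K^2}$ by (\ref{trunc}). It is also at most $C_\varepsilon K^n(2\varepsilon/\delta)^{\abs{k}}$, by (\ref{fourier}) and Claim \ref{degree}. The geometric mean of the two bounds shows that $u_K(i\chi)\to u(i\chi)$, provided $2\varepsilon/\delta<e^{-2\abs{\chi}}$. The same argument applies to $u_K^\pm$. Hence (\ref{CS}) holds without truncation.

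The functions $u^-$ and $u^+$ are trigonometric polynomials of degrees at most $d_{2p}$ and $d_{2q}$. By (\ref{mollify}), their coefficients stay bounded as $\varepsilon\to0$. In this limit we obtain
\begin{align*}
\Big|\sum_{\abs{k}\leq d_n}s_{n,\eta}^{(k)}(\mathbf z)\,e^{-k\chi}\Big|^2\leq Ce^{(d_{2p}+d_{2q})\abs{\chi}},
\end{align*}
with $C$ independent of $\chi$. Letting $\chi\to-\infty$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rotation}]
By Claim \ref{convex} with $p=j-1$ and $q=j+1$, the increments $d_{2j+2}-d_{2j}$ are non-decreasing in $j$. By Claim \ref{degree} they are multiples of $4$. If one of them were positive, we would have $d_{2j}\geq4j-C$, contradicting $d_{2j}\leq2j$. Since $d_0=0$, all $d_{2j}$ vanish. Claim \ref{convex} with $p=0$ then gives $d_n=0$ for every $n$.

Thus $S_n$ is rotation invariant on the set of distinct points. By Lemma \ref{limits}(ii) and induction on $n$, its restriction to each diagonal $\{x_i=x_j\}$ is rotation invariant. The diagonals are invariant sets, so the restriction to their union is invariant as well. Hence every $S_n$ is rotation invariant, and the $S_n$ determine the law of $\Phi$.
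\end{proof}

\end{document}
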